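\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{counter}[subsubsection]{$\!\!$}
\newenvironment{defi}{\begin{counter} \rm {\bf Definition.}}{\end{counter}}
\newenvironment{prop}{\begin{counter} {\bf Proposition.}}{\end{counter}}
\newenvironment{lemm}{\begin{counter} {\bf Lemma.}}{\end{counter}}
\newenvironment{coro}{\begin{counter} {\bf Corollary.}}{\end{counter}}
\newenvironment{rema}{\begin{counter} \rm {\bf Remark.}}{\end{counter}}
\newenvironment{noth}{\begin{counter} \rm}{\end{counter}}
\newenvironment{proo}{{\flushleft \bf Proof:}}{\hfill $\square$ \vspace{4mm}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CH}{CH}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
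\newcommand\QQ{\mathbb{Q}}
\newcommand\GG{\mathbb{G}}
\newcommand\perf{\mathrm{perf}}
\newcommand\sep{\mathrm{sep}}

\begin{document}

\begin{center}
{\Large \bf Unirational surfaces without points over function fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
{\bf Abstract}

\bigskip

\begin{minipage}{12cm}
{\small Let $K$ be the function field of a curve over a field $k$ of odd
characteristic. We construct smooth projective surfaces over $K$ which are
geometrically unirational and simply connected, have points over all
completions of $K$, and have no point over the perfect closure of $K$.
When $k$ is algebraically closed, this shows that the theorem of de Jong and
Starr does not extend to inseparably unirational varieties, even after the
local obstructions are removed and Frobenius base change is allowed. When $k$
is finite, our surfaces have a nonempty Brauer--Manin set. Thus, over every
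global field of odd characteristic, the Brauer--Manin obstruction is not the
only obstruction to the Hasse principle for simply connected unirational
surfaces.}
\end{minipage}
\end{center}

\bigskip

\tableofcontents

\section{Introduction}

\noindent {\bf 1.1. Context.}
Let $K$ be the function field of a curve over a field $k$. When $k$ is
algebraically closed, a smooth projective separably rationally connected
$K$-variety has a rational point, by Graber--Harris--Starr~\cite{GHS} and
de Jong--Starr~\cite{dJS}. When $k$ is finite, the existence of a point on such
a variety is expected to be governed by the Brauer--Manin obstruction, by
analogy with the conjecture of Colliot-Th\'el\`ene over number
fields~\cite{CT}. This paper is about the role of the word ``separably'' in
these two statements.

There are reasons to hope that it can be dropped. Over finite fields it is not
needed, by Esnault's theorem~\cite{Es}. Over $K$ with $k$ algebraically closed,
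Shen~\cite{She} proved that the varieties in a larger class, the freely
rationally connected ones, acquire a point over the perfect closure $K^{\perf}$.
He also proved that they are simply connected. Some local hypothesis is
certainly necessary in general. Indeed, for $p\not\equiv 0,1 \bmod 5$ the surface
$X_0^5+tX_1^5+t^2X_2^5+t^3X_3^5=0$ is geometrically unirational~\cite{SK}, and
comparing valuations shows that it has no point over $k((t))^{\perf}$. Once
local obstructions and obstructions coming from \'etale covers are set aside,
the following problem remains.

\bigskip

\noindent {\bf Question.} {\em Let $X$ be a smooth projective $K$-variety which
is geometrically unirational and geometrically simply connected.

{\rm (a)} If $k$ is algebraically closed and $X$ has a point over every
completion of $K$, does it have a point over $K^{\perf}$?

{\rm (b)} If $k$ is finite and the Brauer--Manin set $X(\mathbf{A}_K)^{\Br}$ is
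nonempty, does $X$ have a point over $K$?}

\bigskip

Part (b) belongs to the search for failures of the Hasse principle which no
known obstruction explains. The examples of Skorobogatov~\cite{Sk} and
Poonen~\cite{Po} are not simply connected. Over number fields, the simply
connected examples of Sarnak--Wang~\cite{SW} and Smeets~\cite{Sm} rest on
conjectures. Over a global function field, Kebekus, Pereira and
Smeets~\cite{KPS} obtained an unconditional simply connected fourfold, by means
of an orbifold version of the Mordell conjecture. The result closest to (b) is
due to Valloni~\cite{Va}. Over every global field of characteristic two, he
gives a supersingular K3 surface whose rational points are Zariski dense but not
dense in the Brauer--Manin set. This concerns weak approximation. As far as we
know, no unirational example without rational points was available.

\bigskip

\noindent {\bf 1.2. Our approach.}
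We answer both parts of the question in the negative, over all function fields
of odd characteristic. The examples are surfaces, which is the smallest possible
dimension.

\bigskip

\noindent {\bf Theorem A.} {\em Let $K$ be the function field of a curve over an
algebraically closed field of odd characteristic. There is a smooth projective
$K$-surface $S$, geometrically unirational and geometrically simply connected,
such that $S(K_v)\ne\emptyset$ for all places $v$ and $S(K^{\perf})=\emptyset$.}

\bigskip

\noindent {\bf Theorem B.} {\em Let $K$ be a global field of odd characteristic.
There is a smooth projective $K$-surface $S$, geometrically unirational and
geometrically simply connected, such that $S(\mathbf{A}_K)^{\Br}\ne\emptyset$
and $S(K^{\perf})=\emptyset$.}

\bigskip

In Theorem B the whole Brauer group is used, including its $p$-primary part.

All our examples come by base change from one surface over $\FF_p(t)$. It is a
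resolution of a surface in $\PP^3$ whose points are the solutions of
$$
N(1+ax^m)=bw^m .
$$
Here $m=p^3+1$, the coefficients $a,b$ are fixed, $x$ runs through the quadratic
algebras over the ground field, and $N$ is the norm. Splitting the quadratic
algebra defines a double cover of this surface. The cover is ramified, so the
fundamental group does not detect it. Nevertheless every global point has to
lift to it: if $x$ generates a quadratic field, the equation forces more
ramification on $x$ than the Hurwitz formula allows. Local points are under no
such constraint. We choose $a$ and $b$ so that the surface has points everywhere
locally while the double cover has none at $t=0$.

Several of the ideas have a history. Unirationality comes from Shioda's theorem
on Fermat surfaces~\cite{Sh}, through a Frobenius map in one variable of the kind
used by Katsura and Sch\"utt~\cite{KS}. The count of ramification is in the style
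of Mason~\cite{Ma}. It can be viewed as an elementary form of the method by which
Church~\cite{Ch}, following Bogomolov, constrains the rational curves on
product-quotient surfaces with symmetric differentials. Church uses that method to
rule out unirationality, whereas our surfaces are unirational and we only control
where the points lift.

\bigskip

\noindent {\bf 1.3. Summary of contents.}
We first define the surfaces and establish their geometric properties
(\S\ref{sec:surfaces}). We then fix the coefficients and construct local points
of a special kind, called {\em elementary} (\S\ref{sec:local}). The absence of
global points, and Theorem~A, are proved next (\S\ref{sec:global}). Finally we
show that after a suitable base change, the elementary local points are
orthogonal to the Brauer group (\S\ref{sec:BM}). This gives Theorem~B.

\section{Norm surfaces} \label{sec:surfaces}

This section introduces a family of surfaces depending on two parameters. All of
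them are twists of one surface over $\FF_p$, whose geometry we then describe.

The following notation is in force throughout the paper. The prime $p$ is odd,
all fields have characteristic $p$, and
$$
e=p+1,\qquad n=p^2-p+1,\qquad m=en=p^3+1 .
$$
These integers are prime to $p$. The integer $e$ is even and at least $4$, and
$n$ is odd and at least $7$. The letter $\ell$ denotes a prime different from $p$.

\subsection{Equations and twists}

\begin{noth} {\bf The surfaces $V_{a,b}$.}
Let $E$ be a field and $a,b\in E^\times$. Let $D_m$ be the integral polynomial
such that $D_m(x+y,xy)=x^m+y^m$. For $c=(c_0,c_1,c_2)$ we put
$$
R_a(c)=c_0^m+a\,D_m(c_1,c_0c_2)+a^2c_2^m ,
$$
and we let $V_{a,b}\subset\PP^3_E$ be the surface with equation
$$
b\,w^m=R_a(c_0,c_1,c_2).
$$
Note that $c\ne 0$ at every point of $V_{a,b}$. To interpret the equation,
consider the binary forms $f_a=aX^m+Z^m$ and $Q_c=c_0X^2-c_1XZ+c_2Z^2$.
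If $Q_c=(z_1X-x_1Z)(z_2X-x_2Z)$, then expanding the product gives
\begin{equation}\label{eq:split}
R_a(c)=f_a(x_1,z_1)\,f_a(x_2,z_2).
\end{equation}
In particular, if $x$ lies in a separable quadratic extension of $E$ with trace
$\Tr$ and norm $N$, then
\begin{equation}\label{eq:norm}
R_a(1,\Tr x,N x)=N(1+ax^m).
\end{equation}
\end{noth}

\begin{lemm} \label{lm:sing}
The surface $V_{a,b}$ is geometrically integral and normal. Its geometric singular
points are those where $w=0$ and $Q_c$ vanishes at two distinct roots of $f_a$.
They are of type $A_{m-1}$.
\end{lemm}

\begin{proo}
We may assume that $E$ is algebraically closed. Write
$f_a=a\prod_{i=1}^m(X-\theta_iZ)$, where the $\theta_i$ are distinct.
By~\eqref{eq:split} we have $R_a(c)=a^2\prod_i L_i(c)$ with
$L_i(c)=Q_c(\theta_i,1)$. Any three of the linear forms $L_i$ are independent,
since their determinant is a Vandermonde determinant up to sign. As $p\nmid m$,
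the singular points are those where $w=0$ and two of the $L_i$ vanish. Near such
a point the equation reads $w^m=(\mathrm{unit})\cdot L_iL_j$, which is of type
$A_{m-1}$. A surface in $\PP^3$ with finitely many singular points is normal and
connected, hence integral.
\end{proo}

\begin{noth} {\bf The surfaces $S_{a,b}$.} \label{twists}
Let $V_0=V_{1,1}$, viewed over $\FF_p$, and let $S_0\to V_0$ be its minimal
resolution. Geometrically, the fibre over a singular point is a chain of
projective lines. We call the union of these fibres the {\em exceptional locus}.
The point $O=(1:0:0:1)$ is a smooth point of $V_0$, so it lies in $S_0(\FF_p)$.

The \'etale group scheme $\mu_m\times\mu_m$ acts on $V_0$ by
$$
(\alpha,\beta)\cdot(c_0:c_1:c_2:w)=(c_0:\alpha c_1:\alpha^2c_2:\beta w).
$$
The action lifts to $S_0$ because the minimal resolution is unique. If
$\alpha^m=a$ and $\beta^m=b$, the same formula defines an isomorphism
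\begin{equation}\label{eq:triv}
V_{a,b}\longrightarrow V_0
\end{equation}
over $E(\alpha,\beta)$. Thus $V_{a,b}$ is the twist of $V_0$ by the Kummer torsor
of $(a,b)$. We let $S_{a,b}$ be the twist of $S_0$ by the same torsor. It is a
smooth projective $E$-surface. It comes with a morphism $S_{a,b}\to V_{a,b}$
which is an isomorphism above the smooth locus, and \eqref{eq:triv} lifts to an
isomorphism $S_{a,b}\to S_0$ over $E(\alpha,\beta)$.
\end{noth}

\subsection{Geometric properties}

We write $\Lambda$ for the Picard group of $S_0\otimes\overline{\FF}_p$.

\begin{prop} \label{pp:geometry}
Let $\Omega$ be a separably closed field and $\overline{S}=S_0\otimes\Omega$.
\begin{enumerate}
\item[\rm (1)] The surface $\overline{S}$ is unirational.
\item[\rm (2)] The surface $\overline{S}$ is simply connected.
\item[\rm (3)] We have $\Pic\overline{S}=\Lambda$. This group is finitely
generated, has no $\ell$-torsion, and its rank is the second Betti number $b_2$.
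\item[\rm (4)] The group $\Br\overline{S}$ has no $\ell$-torsion.
\end{enumerate}
\end{prop}

\begin{proo}
For (1) and (2) we may take $\Omega=\overline{\FF}_p$.

\smallskip

\noindent (1) Put $q=p^3$, so that $m=q+1$. The surface
$x^m+1=z^m(y^m+1)$ is birational to the Fermat surface of degree $q+1$, which is
unirational by~\cite{Sh}. On it, the function $w=z(y^m+1)$ satisfies
$$
w^m=(x^m+1)(y^m+1)^q=(x^m+1)\big((y^q)^m+1\big).
$$
By~\eqref{eq:split}, the formula $(1:x+y^q:xy^q:w)$ defines a rational map from
this surface to $V_0$. It is dominant because $x$ and $y$ are algebraically
independent.

\smallskip

\noindent (2) Every surface in $\PP^3_\Omega$ is simply connected
(\cite{SGA2}, Exp.~XII, Cor.~3.5). Let $T\to\overline{S}$ be a connected finite
\'etale cover. It is trivial over each exceptional chain of projective lines. By
proper base change, it is then trivial over the preimage of the henselization of
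$V_0\otimes\Omega$ at each singular point. Hence the finite part of the Stein
factorization of $T\to V_0\otimes\Omega$ is \'etale, so it has degree one.

\smallskip

\noindent (3) By (2), the Picard group has no $\ell$-torsion. Therefore the
Picard scheme has dimension zero. So $\Pic\overline{S}=\Lambda$ is the
N\'eron--Severi group, which is finitely generated. The equality of the Picard
number with $b_2$ holds for every unirational surface~\cite{Sh}.

\smallskip

\noindent (4) By (2) and Poincar\'e duality, the groups $H^1$ and $H^3$ of
$\overline{S}$ vanish, with coefficients in $\ZZ/\ell\ZZ$ as well as in
$\QQ_\ell$. Comparing Euler characteristics, we see that
$H^2(\overline{S},\mu_\ell)$ has dimension $b_2$. By (3), so has
$\Lambda/\ell\Lambda$. We conclude with the Kummer sequence
$0\to\Lambda/\ell\Lambda\to H^2(\overline{S},\mu_\ell)\to(\Br\overline{S})[\ell]\to0$.
\end{proo}

\begin{coro} \label{co:finite}
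If $F$ is a finite field and $a,b\in F^\times$, then $S_{a,b}(F)\ne\emptyset$.
\end{coro}

\begin{proo}
The odd cohomology vanishes and $H^2$ is spanned by classes of divisors. So the
Lefschetz formula gives $\#S_{a,b}(F)=1+\tau\cdot\#F+(\#F)^2$, where $\tau\in\ZZ$
is the trace of Frobenius on the geometric Picard group. This number is congruent
to $1$ modulo $p$.
\end{proo}

\subsection{Elementary points}

\begin{defi} \label{df:elementary}
Let $E$ be a field. A point of $S_0(E)$ is {\em elementary} if the image of the
morphism $\Spec E\to S_0$ is a closed point or lies in the exceptional locus.
A point of $S_{a,b}(E)$ is {\em elementary} if its image in
$S_0(E(\alpha,\beta))$, under the isomorphism of~\ref{twists}, is elementary.
\end{defi}

This does not depend on the choice of the roots $\alpha,\beta$, and it is
preserved by extension of $E$.

\begin{lemm} \label{lm:CH0}
Every elementary point $y\in S_0(E)$ is rationally equivalent to $O$ on
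$S_0\otimes E$.
\end{lemm}

\begin{proo}
Assume first that $y$ is defined over a finite subfield $F\subset E$. We use the
theorem of Kato and Saito~\cite{KaS}: for a smooth projective geometrically
connected variety $X$ over $F$, the group of classes of zero-cycles of degree
zero is isomorphic to the kernel of
$\pi_1^{\mathrm{ab}}(X)\to\Gal(\overline{F}/F)$. For $X=S_0\otimes F$ this kernel
is trivial by~\ref{pp:geometry}(2). Hence $y$ is equivalent to $O$.

Otherwise, $y$ maps to the generic point of an exceptional curve. Let
$F\subset E$ be the field of constants of that curve. Then $y$ lies on a
geometrically irreducible exceptional curve of $S_0\otimes F$. This is a smooth
curve of genus zero over a finite field, hence a projective line. So $y$ is
equivalent to an $F$-point, and the first case applies.
\end{proo}

\section{Local points} \label{sec:local}

We now specialize the parameters, and show that the resulting surface has an
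elementary point over every completion of $\FF_p(t)$.

\subsection{The surface $S$}

For the rest of the paper we put
$$
A=t^{e/2}(t-1),\qquad B=t(t-1),\qquad a=A^n,\qquad b=B^n ,
$$
and $V=V_{a,b}$, $S=S_{a,b}$. These are surfaces over $\FF_p(t)$. In~\ref{twists}
we may take $\alpha=A^{1/e}$ and $\beta=B^{1/e}$.

\subsection{Construction of the points}

We shall use repeatedly that in a complete discretely valued field of
characteristic $p$, a unit congruent to $1$ has roots of all orders prime to $p$
which are congruent to $1$.

\begin{prop} \label{pp:local}
Let $E$ be the completion of $\FF_p(t)$ at a place $v$. Then $S(E)$ contains an
elementary point $P_v$.
\end{prop}

\begin{proo}
We distinguish four cases.

\smallskip

\noindent (a) {\em The place $v$ is not $0$, $1$ or $\infty$.} Let $F\subset E$
be the residue field, and let $\bar a,\bar b\in F^\times$ be the residues of
$a,b$. The quotients $a/\bar a$ and $b/\bar b$ are $m$-th powers in $E$, so
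$S\otimes E\simeq S_{\bar a,\bar b}\otimes E$. Take for $P_v$ an $F$-point of
$S_{\bar a,\bar b}$, which exists by~\ref{co:finite}. Its image in $S_0$ is
defined over the finite field $F(\bar a^{1/m},\bar b^{1/m})$, so it is elementary.

\smallskip

\noindent (b) {\em The place $t=1$.} The unit $A/B=t^{e/2-1}$ is congruent to $1$,
so it is $w^e$ for some $w\in E$. Then $bw^m=a=R_a(0,1,0)$. Thus $(0:1:0:w)$ is a
smooth point of $V$. Its image in $V_0$ is $(0:1:0:\zeta)$ with $\zeta^e=1$, so
it is elementary.

\smallskip

\noindent (c) {\em The place $t=\infty$.} We have $A^2/B=t^e(1-t^{-1})=w^e$ for
some $w\in E$. Then $bw^m=a^2=R_a(0,0,1)$. Thus $(0:0:1:w)$ is a smooth point of
$V$. Its image in $V_0$ is $(0:0:1:\zeta)$ with $\zeta^e=1$, so it is elementary.

\smallskip

\noindent (d) {\em The place $t=0$.} Let $E'=E(\tau)$ with $\tau^2=t$, and let
$N$ be the norm of $E'/E$. Since $n$ is odd, $a=-\tau^m(1-t)^n$. Hence
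$x_0=\tau^{-1}(1-t)^{-1/e}$ satisfies $ax_0^m=-1$. Moreover
$z_0=\big(\tau(1-t)^{1/2}\big)^n$ has norm $(-t(1-t))^n=b$. For $i\ge1$ put
$$
w_i=t^i,\qquad z_i=z_0\,w_i^{m/2},\qquad x_i=x_0(1-z_i)^{1/m}.
$$
Then $1+ax_i^m=z_i$ and $N(z_i)=bw_i^m$. By~\eqref{eq:norm}, the point
$(1:\Tr x_i:Nx_i:w_i)$ lies in $V(E)$. It is smooth since $w_i\ne0$, so it lifts
to $S(E)$.

As $i\to\infty$, these points of $V$ converge to $(1:0:Nx_0:0)$. The corresponding
form $Q_c$ has the roots $\pm x_0$, which are distinct roots of $f_a$ because $m$
is even. So the limit is a singular point, by~\ref{lm:sing}. Since $S(E)$ is
compact, a subsequence of the lifts converges to a point $P_v\in S(E)$ lying above
this singular point. This point is elementary.
\end{proo}

\section{Global points} \label{sec:global}

This section shows that $S$ acquires no point over a large class of function
fields. The main step is a bound for the solutions of the norm equation in
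quadratic fields. In \ref{ss:quadratic} and \ref{ss:nonexistence}, the field $k$
is algebraically closed and $K$ is the function field of a smooth projective
connected $k$-curve $C$ of genus $g$.

\subsection{The norm equation in quadratic fields} \label{ss:quadratic}

\begin{prop} \label{pp:key}
Let $K'/K$ be a quadratic field extension with norm $N$. Let $\xi\in K'$ be a
nonconstant function such that $N(1+\xi^n)$ is an $n$-th power in $K$. Then $\xi$
has at most $8g-8$ distinct zeros and poles.
\end{prop}

In particular, no such $\xi$ exists when $g\le1$.

\begin{proo}
Let $\pi:C'\to C$ be the double cover corresponding to $K'$, and let $g'$ be the
genus of $C'$. The cover is separable since $p$ is odd.

If $\xi=\xi_1^p$ with $\xi_1\in K'$, then $N(1+\xi^n)=N(1+\xi_1^n)^p$. As $p$ is
prime to $n$, the function $\xi_1$ again satisfies the hypothesis, and it has the
same zeros and poles as $\xi$. A nonconstant function is not a $p^j$-th power for
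all $j$. So we may assume that $\xi:C'\to\PP^1$ is separable. Let $\delta$ be its
degree. It is enough to prove that $\delta\le4g-4$.

\smallskip

\noindent (a) {\em Assume that $\xi\notin K$.} Then $K'$ is the compositum of $K$
and $k(\xi)$. Castelnuovo's inequality (\cite{St}, Thm.~3.11.3) gives
$g'\le2g+\delta-1$. Writing $r_P$ for the ramification index of $\xi$ at $P$, we
deduce from the Hurwitz formula that
\begin{equation}\label{eq:hurwitz}
\sum_{P\in C'}(r_P-1)\le 2g'-2+2\delta\le 4g-4+4\delta .
\end{equation}
Let $D$ be the divisor of zeros of $1+\xi^n$. It has degree $n\delta$. Since the
polynomial $1+T^n$ has simple roots, each point $P$ of $D$ occurs with
multiplicity $r_P$. The divisor of poles of $1+\xi^n$ is divisible by $n$, and so
is the divisor of $N(1+\xi^n)$. Hence $\pi_*D$ is divisible by $n$. It follows
that the support of $\pi_*D$ has at most $\delta$ points, and that of $D$ has at
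most $2\delta$ points. Therefore the left-hand side of~\eqref{eq:hurwitz} is at
least $n\delta-2\delta$. We obtain $(n-6)\delta\le4g-4$, and we conclude because
$n\ge7$.

\smallskip

\noindent (b) {\em Assume that $\xi\in K$.} Then $\xi:C\to\PP^1$ is separable of
degree $\delta_0=\delta/2$. By hypothesis $(1+\xi^n)^2$ is an $n$-th power in $K$.
Since $n$ is odd, all the zeros of $1+\xi^n$ on $C$ have multiplicity divisible by
$n$. So there are at most $\delta_0$ of them. The Hurwitz formula on $C$ gives
$(n-1)\delta_0\le2g-2+2\delta_0$. Thus $(n-3)\delta\le4g-4$, and we conclude
again.
\end{proo}

\subsection{Nonexistence of points} \label{ss:nonexistence}

A nonconstant function $t\in K$ makes $K$ an extension of $\FF_p(t)$, so that
$S(K)$ makes sense.

\begin{prop} \label{pp:nopoint}
Assume that $t:C\to\PP^1$ has degree $d>8g-8$ and is \'etale above $0$ and $1$.
Then $S(K^{\perf})=\emptyset$.
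\end{prop}

\begin{proo}
It is enough to show that $V$ has no point over $K_j=K^{1/p^j}$, for any $j\ge0$.
This field is again a function field of genus $g$ over $k$. Its places correspond
bijectively to those of $K$, with ramification index $p^j$. Suppose that
$(c_0:c_1:c_2:w)\in V(K_j)$.

\smallskip

\noindent (a) {\em Assume that $Q_c$ is a product of two linear forms over $K_j$.}
By~\eqref{eq:split} we have
$$
bw^m=f_a(x_1,z_1)\,f_a(x_2,z_2)
$$
with $(x_i,z_i)\in K_j^2\setminus\{0\}$. Let $v$ be the normalized valuation of
$K_j$ at a place above $t=0$. Then $v(b)=p^jn$, and $v(a)=p^jm/2$ is congruent to
$m/2$ modulo $m$. So $ax_i^m$ and $z_i^m$ have different valuations. It follows
that $f_a(x_i,z_i)$ is nonzero, with valuation divisible by $m/2$. Hence $m/2$
divides $p^jn$, that is, $e/2$ divides $p^j$. This is impossible, because $e/2$ is
greater than $1$ and prime to $p$.

\smallskip

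\noindent (b) {\em Assume that $Q_c$ is irreducible over $K_j$.} We may take
$c_0=1$. Let $x\ne0$ be a root of $Q_c(X,1)$, let $K'=K_j(x)$, and put $\xi=Ax^e$.
Then $\xi^n=ax^m$, and \eqref{eq:norm} becomes
$$
N(1+\xi^n)=(Bw^e)^n .
$$
There are at least $d$ places of $K'$ above $t=1$. At each of them, $A$ has
valuation $p^j$ or $2p^j$. This is not divisible by $e$, since $e\ge4$ is prime to
$p$. So each of these places is a zero or a pole of $\xi$. In particular $\xi$ is
nonconstant. Proposition~\ref{pp:key}, applied to $K'/K_j$, gives $d\le8g-8$.
This is a contradiction.
\end{proo}

\subsection{Proof of Theorem A}

It remains to find suitable functions $t$. We do this over any perfect field,
with a condition on the degree that will serve in Section~\ref{sec:BM}.

\begin{lemm} \label{lm:t}
Let $C$ be a smooth projective geometrically connected curve over a perfect field
$k$ of odd characteristic, and let $d_0\ge1$. There exist morphisms
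$t:C\to\PP^1_k$, \'etale above $0$, $1$ and $\infty$, whose degree is an
arbitrarily large multiple of $d_0$.
\end{lemm}

\begin{proo}
Choose a separable morphism $u:C\to\PP^1$, and a nonconstant squarefree polynomial
$h\in k[u]$ vanishing at all its finite branch points. The ring $k[u]/(h)$ is a
product of perfect fields. So there are monic polynomials $H$ with
$H^p\equiv1-u \bmod h$, whose degree is an arbitrarily large multiple of $d_0$.
We take $\deg H>\deg h$ and put
$$
U=u+(H+h)^p,\qquad W=u+H^p,\qquad t=-U/W .
$$
The polynomials $U$ and $W$ are coprime, because $U-W=h^p$ and
$W\equiv1 \bmod h$. The polynomials $U$, $W$ and $U+W$ have degree $p\deg H$, and
their derivatives are $1$, $1$ and $2$. Hence the map $u\mapsto t$ has degree
$p\deg H$ and is \'etale above $0$, $\infty$ and $1$. It sends $u=\infty$ and the
roots of $h$ to $-1$, which is none of these three points. So the composite
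$t:C\to\PP^1$ is \'etale above them.
\end{proo}

\begin{noth} {\bf End of the proof.}
Let $K=k(C)$ with $k$ algebraically closed. Choose $t$ as in~\ref{lm:t}, of degree
greater than $8g-8$. By~\ref{pp:geometry}, the surface $S\otimes K$ is
geometrically unirational and geometrically simply connected.
By~\ref{pp:nopoint}, it has no point over $K^{\perf}$.

Let $v$ be a place of $K$. If $v$ lies above $0$, $1$ or $\infty$, then $K_v$
contains the corresponding completion of $\FF_p(t)$, and $S(K_v)\ne\emptyset$
by~\ref{pp:local}. Otherwise $a$ and $b$ are units at $v$, hence $m$-th powers in
$K_v$. Then $S\otimes K_v\simeq S_0\otimes K_v$ contains the point $O$. This proves
Theorem~A. \hfill $\square$
\end{noth}

\section{The Brauer--Manin pairing} \label{sec:BM}

We now work over global fields. We first bound the order of the values taken by
the Brauer--Manin pairing on our local points. Then we make these values vanish
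by a base change which creates no new Brauer class of order prime to $p$.

We fix points $P_v$ as in~\ref{pp:local}. Let $E$ be a finite extension of
$\FF_p(t)$. Every completion $E_w$ contains a completion of $\FF_p(t)$, so we get
elementary points $P_w\in S(E_w)$. As $S$ is proper, they form an adelic point.
For $\gamma\in\Br(S\otimes E)$ we put
$$
I_E(\gamma)=\sum_w\inv_w\gamma(P_w)\ \in\QQ/\ZZ .
$$
By the reciprocity law, $I_E$ vanishes on the image of $\Br E$. If $E'/E$ is a
finite separable extension, restriction multiplies local invariants by local
degrees. Therefore
\begin{equation}\label{eq:degree}
I_{E'}(\gamma_{E'})=[E':E]\;I_E(\gamma).
\end{equation}

\subsection{A bound on the order}

\begin{lemm} \label{lm:order}
For all $E$ and all $\gamma\in\Br(S\otimes E)$, we have $2e^2\,I_E(\gamma)=0$.
\end{lemm}

\begin{proo}
Let $L=E(\mu_e,A^{1/e},B^{1/e})$. Since $e$ divides $p^2-1$, we have
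$\mu_e\subset\FF_{p^2}$. So $[L:E]$ divides $2e^2$, by Kummer theory. Identify
$S\otimes L$ with $S_0\otimes L$. By~\ref{lm:CH0}, for every place $w$ of $L$ the
point $P_w$ is rationally equivalent to $O$ over $L_w$. On a proper variety over a
field, the pairing of zero-cycles with the Brauer group factors through rational
equivalence (\cite{CTS}, \S6.4). Hence $\gamma_L(P_w)$ is the image of the global
class $\gamma_L(O)\in\Br L$. The reciprocity law gives $I_L(\gamma_L)=0$, and we
conclude by~\eqref{eq:degree}.
\end{proo}

\subsection{The Brauer group under base change}

Let $F$ be a finite field, let $C$ be a smooth projective geometrically connected
$F$-curve, and let $t:C\to\PP^1_F$ be \'etale above $0$, $1$ and $\infty$. We put
$K=F(C)$ and $K_0=F(t)$. The extension $K/K_0$ is separable, so the two fields
have a common separable closure $\Omega$.

\begin{lemm} \label{lm:descent}
Every class in $\Br(S\otimes K)$ of order a power of $\ell$ is the sum of a class
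coming from $\Br(S\otimes K_0)$ and a class coming from $\Br K$.
\end{lemm}

\begin{proo}
Let $E$ be $K_0$ or $K$, and let $\Br_1(S\otimes E)$ be the kernel of the
restriction to $\Br(S\otimes\Omega)$. By~\ref{pp:geometry}(4), it contains all
classes of order a power of $\ell$. Since $H^3(E,\GG_m)=0$ for a global field, the
Hochschild--Serre spectral sequence gives an exact sequence
$$
\Br E\longrightarrow\Br_1(S\otimes E)\longrightarrow
H^1(E,\Pic(S\otimes\Omega))\longrightarrow0 ,
$$
compatible with restriction from $K_0$ to $K$. Put
$\Lambda_\ell=\Pic(S\otimes\Omega)\otimes\ZZ_{(\ell)}$. The $\ell$-primary part of
the last group is $H^1(E,\Lambda_\ell)$. So it is enough to prove that
$H^1(K_0,\Lambda_\ell)\to H^1(K,\Lambda_\ell)$ is surjective.

Let $F'/F$ be a finite extension containing $\mu_e$, over which generators of
$\Lambda$ are defined. The field $M=F'(t)(A^{1/e},B^{1/e})$ is Galois over $K_0$,
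and $S\otimes M\simeq S_0\otimes M$. By~\ref{pp:geometry}(3), the module
$\Lambda_\ell$ is torsion-free and $\Gal(\Omega/M)$ acts trivially on it. A
continuous homomorphism from a profinite group to a torsion-free discrete group is
trivial. So inflation gives an isomorphism
$$
H^1(\Gal(EM/E),\Lambda_\ell)\simeq H^1(E,\Lambda_\ell).
$$
Finally, consider the field $K\cap M$. Being contained in $K$, it has field of
constants $F$ and is unramified over $K_0$ at $0$, $1$ and $\infty$. Being
contained in $M$, it is unramified at all the other places. Since $\PP^1$ is
geometrically simply connected, $K\cap M=K_0$. Thus $\Gal(KM/K)=\Gal(M/K_0)$, and
the restriction map is bijective.
\end{proo}

\subsection{Proof of Theorem B}

Write $K=F(C)$, with $C$ geometrically connected of genus $g$ over the finite field
$F$. By~\ref{lm:t}, we may choose $t:C\to\PP^1_F$ \'etale above $0$, $1$ and
$\infty$, of degree $d>8g-8$ divisible by $2e^2$. By~\ref{pp:geometry}, the surface
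$S\otimes K$ is geometrically unirational and geometrically simply connected.
Proposition~\ref{pp:nopoint}, applied over $\overline{F}$, shows that it has no
point over $K^{\perf}$.

We claim that $I_K(\gamma)=0$ for all $\gamma\in\Br(S\otimes K)$. This group is
torsion, so we may assume that the order of $\gamma$ is a power of a prime. If this
prime is $p$, the claim follows from~\ref{lm:order}, because $2e^2$ is prime to
$p$. Otherwise, by~\ref{lm:descent}, we may assume that $\gamma$ is the restriction
of a class $\gamma_0\in\Br(S\otimes K_0)$. Then \eqref{eq:degree} and
\ref{lm:order} give
$$
I_K(\gamma)=d\cdot I_{K_0}(\gamma_0)=0 .
$$
Thus the adelic point $(P_w)$ belongs to $S(\mathbf{A}_K)^{\Br}$. This proves
Theorem~B. \hfill $\square$

\subsection{Conclusion}

Since the surfaces of Theorem~B are geometrically simply connected, applying the
Brauer--Manin obstruction to their finite \'etale covers gives nothing more. What
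accounts for the absence of points is the ramified double cover on which $Q_c$
splits. In the proof of~\ref{pp:nopoint}, part (b) shows that global points lift to
this cover, and part (a) shows that it has no point above $t=0$.

For $K=k(t)$, Theorem~A needs no base change. For instance, in characteristic $3$
the example is the minimal resolution of the surface
$$
t^7(t-1)^7\,w^{28}=c_0^{28}+t^{14}(t-1)^7\,D_{28}(c_1,c_0c_2)
+t^{28}(t-1)^{14}\,c_2^{28}.
$$

The construction has two limits. First, it does not cover characteristic $2$: the
local point at $t=0$ uses that $m$ is even, and $m$ must be prime to $p$. Second,
our surfaces are of general type, being resolutions of surfaces of degree $m\ge28$
with rational double points. We do not know whether Theorems~A and~B hold with K3
surfaces, or with Fano varieties of higher dimension.

\end{document}
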